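\documentclass{article}

\usepackage[numbers]{natbib}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assump}[theorem]{Assumption}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\com}{\leftrightarrow}
\newcommand{\eps}{\epsilon}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}

\begin{document}

\title{Self-organized criticality of high-dimensional lattice forest fires near the critical time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the forest fire model on the nearest-neighbour lattice in dimension $d\geq 11$. Edges open at rate $1$, each vertex is struck by lightning at rate $\lambda$, and a strike closes all edges of the cluster that it hits. On the complete graph these dynamics were shown by R\'{a}th and T\'{o}th to be self-organized critical.

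We prove that, as $\lambda\to0$, the lattice model self-organizes in the same way during a period of length $\lambda^{\alpha}$ after the percolation time, for any $\alpha\in(6/d,1)$. The forest burns at a constant rate, which we identify, and its cluster size distribution stays asymptotic to that of critical percolation. For $\alpha>18/(d+12)$ we follow this distribution up to its cutoff at size $\lambda^{-2}$ and show that fire sizes have a Gamma$(1/2)$ limit law. The behaviour at a fixed time beyond the percolation time remains open.
\end{abstract}

\section{Introduction}

In a forest fire model, percolation clusters are left to grow until they are hit by lightning, which destroys them. Lightning is rare, so only very large clusters notice it. Drossel and Schwabl \cite{DS} proposed that on $\Z^d$ this feedback holds the system at a critical point, without any parameter being tuned. Above six dimensions, the resulting state is predicted to have the exponents of mean field percolation \cite{CFO,CDS}.

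On the complete graph this picture is a theorem of R\'{a}th and T\'{o}th \cite{RT}, and Crane, Freeman and T\'{o}th \cite{CFT} went on to describe the life of a single cluster. Both papers rely on a closed equation of Burgers type for the generating function of the cluster sizes. On a lattice there is no closed equation, because each fire leaves a trail of damage that shapes all later fires. In the plane these trails are known to invalidate the mean field heuristics \cite{KMS,BN2}.

In this article we show that for $d\geq11$ the conclusions of the mean field theory hold on the lattice, with exact constants, throughout a period that follows the percolation time. This period shrinks as the lightning rate tends to zero, but it is polynomially longer than the time in which the large clusters are built and burnt. We know of no published result that establishes a self-organized critical state for the nearest-neighbour model in any dimension $d\geq3$. The model and our results are set out in Sections \ref{modelsec} and \ref{resultsec}, and earlier work is discussed in Section \ref{litsec}.

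\subsection{The Lattice Forest Fire Model}\label{modelsec}

We run the dynamics of \cite{RT,CFT} on the nearest-neighbour torus $(\Z/n\Z)^d$. At time $0$ every edge is closed. After that the process is driven by independent Poisson clocks.
\begin{itemize}
\item Each edge has a \emph{growth clock} of rate $1$. When it rings the edge opens, if it is not open already.
\item Each vertex has a \emph{fire clock} of rate $\lambda$. When it rings, all vertices in the open cluster of that vertex \emph{burn}, and all edges of the cluster close.
\end{itemize}
Let $C_t$ be the number of vertices in the cluster of the origin at time $t$. The rate at which the origin burns is
$$\varphi(t)=\lambda\,\E[C_t].$$

Without fires we would see bond percolation with parameter $p(t)=1-e^{-t}$. Write $\P_t$ for this percolation on $\Z^d$, $\mc{C}$ for the cluster of the origin, $\chi(t)$ for its mean size and $t_c$ for the critical time. When $d\geq11$ there are constants $A,B\in(0,\infty)$ such that
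\begin{equation}\label{AB}
\P_{t_c}[|\mc{C}|\geq k]\sim\frac{A}{\sqrt{\pi k}}\quad(k\to\infty),\hspace{2pc}\chi(t)\sim\frac{B}{t_c-t}\quad(t\uparrow t_c).
\end{equation}
Such asymptotics are known in high dimensions \cite{HS2,BRN,BRH}, and we will recover them in Corollary \ref{constants}.

Let us see when fires start to matter. At time $t_c-\delta$ the large clusters have size about $\delta^{-2}$ and keep that size for a time about $\delta$. Each is therefore struck with probability about $\lambda/\delta$. So the natural unit of time is $\lambda$ and the natural size of a fire is $\lambda^{-2}$. We will follow the process for a polynomially large number of these units.

\begin{assump}\label{ass}
We fix $d\geq11$ and $\alpha\in(6/d,1)$, and set $\eps=\lambda^\alpha$. Limits are taken as $\lambda\to0$, with any choice of side length $n\geq\lambda^{-d}$.
\end{assump}

In particular, we may send $n\to\infty$ first.

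\subsection{Cluster Sizes and Fire Sizes}\label{resultsec}

Our first result is that the forest burns at a constant rate, determined by the amplitudes in \eqref{AB}.

\begin{theorem}\label{ratethm}
Under Assumption \ref{ass},
$$\P[\text{the origin burns by time }t_c+\eps]\;\sim\;\int_{t_c}^{t_c+\eps}\varphi(t)\,dt\;\sim\;\varphi_*\eps,\hspace{1.5pc}\text{where }\varphi_*=\frac{A^2}{2B}.$$
\end{theorem}

This is exactly the amount of burning that keeps the forest critical. Define
$$\pi_\lambda(k)=\frac{A}{2\sqrt{\pi}}\int_k^\infty y^{-3/2}\,e^{-(B\lambda/A)^2y}\,dy,$$
and note that $\pi_\lambda(k)\sim\P_{t_c}[|\mc{C}|\geq k]$ when $1\ll k\ll\lambda^{-2}$.

\begin{theorem}\label{tailthm}
Under Assumption \ref{ass}, let $k=k(\lambda)\to\infty$ satisfy $k=O(\lambda^{-2})$ and $k\leq\lambda\eps^{-2-d/6+\delta}$ for some fixed $\delta>0$. Then
$$\frac1\eps\int_{t_c}^{t_c+\eps}\left|\frac{\P[C_t\geq k]}{\pi_\lambda(k)}-1\right|dt\to0.$$
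\end{theorem}

Without fires, the tail would level off at a value of order $\eps$ once $k$ exceeded $\eps^{-2}$, because of the infinite cluster. The range in Theorem \ref{tailthm} always goes beyond $\eps^{-2}$ by a power of $1/\lambda$. If $\alpha>18/(d+12)$ then the last condition on $k$ is redundant, and we can also describe the fires.

\begin{theorem}\label{firethm}
Under Assumption \ref{ass}, suppose that $\alpha>18/(d+12)$. Let $\Xi$ be the number of vertices in the first fire that burns the origin. Conditionally on this fire occurring by time $t_c+\eps$, the variable $\lambda^2\Xi$ converges in law to $\frac{A^2}{2B^2}\mc{N}^2$, where $\mc{N}$ is a standard normal variable.
\end{theorem}

\begin{remark}
We do not reach fixed times $t>t_c$ or the stationary state, and we do not construct a process with $\lambda=0$. Our control on the geometry of clusters comes from comparison with percolation, and extends only to the correlation length $\eps^{-1/2}$. A box of that side has volume $V=\eps^{-d/2}$. The condition $\alpha>6/d$ makes $\lambda\gg V^{-1/3}$, so that clusters burn before they feel the size of such a box.
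\end{remark}

\subsection{Structure of the paper}

Section \ref{gensec} derives an exact, but not closed, equation for the generating function of $C_t$. It also shows that, given the past fires, the forest is a percolation in a random environment. We never determine the law of this environment. Instead, we work with the first three moments of a single random variable $u$, which is the generating function conditional on the environment.

In Section \ref{staticsec} we show, for a wide class of environments, that the second moment of $u$ gives the rate at which large clusters merge and the third moment gives the density of their branch points. That section is about percolation alone. Section \ref{envsec} applies it to the forest.

The theorems are proved in Section \ref{socsec}. There, the moment equations bound the burning rate from above and characteristic curves bound it from below. The two bounds agree, and this forces $u$ to be asymptotically deterministic.

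We write $\lesssim$ for inequality up to a constant that does not depend on $\lambda$, and $\Lambda_r$ for $[-r,r]^d\cap\Z^d$. Assumption \ref{ass} is in force everywhere except Section \ref{staticsec}.

\subsection{Relationships to other models}\label{litsec}

Our model is the bond version of the Drossel-Schwabl model, which D\"{u}rre \cite{D} constructed in infinite volume for fixed $\lambda$. Its behaviour near $t_c$ as $\lambda\to0$ was first considered by van den Berg and Brouwer \cite{BB}, in the plane. Kiss, Manolescu and Sidoravicius \cite{KMS} proved that a planar lattice needs a time bounded away from zero to recover from the burning of an infinite cluster. Van den Berg and Nolin \cite{BN1} and Lam and Nolin \cite{LN} studied the successive near-critical fires in planar models. When clusters burn on reaching a large fixed size, a typical vertex is still unburnt some time after $t_c$ \cite{BN2}, which should be contrasted with Theorem \ref{ratethm}.

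The closest earlier result in high dimensions is that of Ahlberg, Duminil-Copin, Kozma and Sidoravicius \cite{ADKS}. They showed that the lattice recovers quickly from one removal of a slightly supercritical infinite cluster. Here we must handle an unbounded number of generations of fires, each depending on the previous ones. The construction on $\Z^d$, $d\geq3$, of a forest fire with $\lambda=0$, or of the frozen percolation of Aldous \cite{A}, is listed as open in \cite{RSY}.

Our limit laws have mean field counterparts. The relation between the burning rate and the amplitude of the $k^{-1/2}$ tail appears in \cite{RT}. For mean field frozen percolation, the limit law of the fire sizes is due to R\'{a}th \cite{R}, and the tempered stable measure in $\pi_\lambda$ appears in the work of R\'{a}th, Sz\H{o}ke and Yeo \cite{RSY}.

Several of our tools are borrowed. The Burgers equation and its characteristics come from \cite{RT,CFT}, and conditioning on ages comes from Crane, R\'{a}th and Yeo \cite{CRY}. Green vertices and the associated diagrams go back to \cite{AB,BA}, and our quantity $\Pi$ is the two-ghost probability of \cite{H1}. Decoupling several arms by means of the incipient infinite cluster is an idea used for homogeneous percolation in \cite{BRN,BRH,CCHS2}. We carry it out in a random environment, using the theorem of Chatterjee, Chinmay, Hanson and Sosoe \cite{CCHS}.

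\section{The Generating Function of the Forest}\label{gensec}

Colour each vertex green with probability $g$, independently of everything else. A cluster is \emph{green} if it contains a green vertex, and $x\com\mc{G}$ means that the cluster of $x$ is green.

\subsection{Facts about percolation}

Let $M(t,g)=\P_t[0\com\mc{G}]$. We use the following results, valid for $d\geq11$.
\begin{enumerate}
\item[(P1)] For $t<t_c$, the Fourier transform of $x\mapsto\P_t[0\com x]$ is non-negative and $\lesssim|\xi|^{-2}$ on $[-\pi,\pi]^d$, uniformly in $t$. In particular the critical triangle diagram is finite \cite{HS1,FH}.
\item[(P2)] We have $\chi(t)\asymp(t_c-t)^{-1}$ for $t<t_c$, $M(t_c,g)\asymp\sqrt g$, and $M(t,g)\lesssim(t-t_c)_++\sqrt g$. Hence $\P_t[|\mc{C}|\geq k]\lesssim(t-t_c)_++k^{-1/2}$. See \cite{AN,BA,H2}.
\item[(P3)] We have $\partial_tM\leq2dM\partial_gM$ \cite{AB}. Since $\partial_gM\leq M/g$, it follows from (P2) that $0\leq\partial_tM\lesssim1$ for $t\leq t_c+\sqrt g$.
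\item[(P4)] There is a probability measure $\nu$, the incipient infinite cluster measure, such that for each cylinder event $F$,
$$\P_{t_c}[F\mid0\com V\text{ off }D]\to\nu(F)\quad\text{as }r\to\infty,$$
uniformly over sets $V,D\subseteq\Z^d\setminus\Lambda_r$ for which the conditioning has positive probability \cite[Theorem 1.1]{CCHS}.
\end{enumerate}
Here a cylinder event depends on finitely many edges, and `off $D$' means by a path with no vertex in $D$. We also use the BK inequality, and the fact that percolation cluster sizes on the torus are stochastically smaller than on $\Z^d$ \cite{BS}.

\subsection{An exact evolution equation}

Let $f(k)=1-(1-g)^k$, let $e_1,\ldots,e_d$ be the coordinate vectors, and define
\begin{align*}
m(t,g)&=\E[f(C_t)],\hspace{2pc}N(t,g)=\E\left[g-f(C_t)/C_t\right],\hspace{2pc}\Gamma=2N-g\,\partial_gN,\\
\Pi(t,g)&=\sum_{i=1}^d\P[0\text{ and }e_i\text{ lie in distinct green clusters at time }t].
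\end{align*}
Since $\partial_gN=\E[1-(1-g)^{C_t-1}]$ is non-negative and lies in $[m-g,m]$, we have
\begin{equation}\label{Nm}
N=\int_0^gm(t,g')\,dg'+O(g^2),\hspace{1pc}0\leq N\leq gm,\hspace{1pc}\Gamma=2N-gm+O(g^2).
\end{equation}
If $J$ is the number of green vertices in the cluster of the origin, a calculation with the binomial distribution gives
\begin{equation}\label{GammaJ}
\Gamma=\E\left[(J-2)_+/C_t\right].
\end{equation}

\begin{lemma}\label{burgers}
For all $t$ and $g$ we have $\partial_tN=\Pi+\lambda m-g\varphi(t)$.
\end{lemma}
\begin{proof}
The quantity $n^dN$ is the expected sum of $gk-f(k)$ over all clusters, where $k$ is the size of the cluster. A merger of clusters of sizes $k$ and $l$ increases this sum by $f(k)+f(l)-f(k+l)=f(k)f(l)$, which accounts for $\Pi$. A cluster of size $k$ burns at rate $\lambda k$. The sum then decreases by $gk-f(k)$, because singletons contribute zero.
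\end{proof}

The \emph{age} $a_t(x)$ is the time since $x$ last burned, or $t$ if it has not burned. The next lemma is proved in \cite{CRY} for the complete graph.

\begin{lemma}\label{ages}
Given the ages at time $t$, the edges are independent, and $xy$ is open with probability $1-e^{-\min(a_t(x),a_t(y))}$.
\end{lemma}
\begin{proof}
Condition on the fire clocks, and prescribe the vertex set burnt by each strike in $[0,t]$. This fixes, for each edge $e$, the last time $s_e$ at which an endpoint of $e$ burns, with $s_e=0$ if there is none. To check in turn that each strike burns the prescribed set, we need only look at the edges meeting that set, up to the time of that strike. So the prescription involves the clock of $e$ only during $[0,s_e]$. The edge $e$ is open at time $t$ if and only if its clock rings in $(s_e,t]$.
\end{proof}

\subsection{First estimates}

It is convenient to start slightly before $t_c$. Fix a constant $S>2$ and set
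$$t_0=t_c-\sqrt{\lambda\eps},\hspace{1pc}t_1=t_0+S\eps,\hspace{1pc}W=[t_0,t_1],\hspace{1pc}\Phi(t)=\int_{t_0}^t\varphi(s)\,ds.$$
Note that $t_c-t_0=o(\eps)$. Let $\mc{B}_t$ be the set of edges whose clocks have rung by time $t$. This is a percolation on the torus, and it contains the forest. In particular $m\leq M$.

\begin{lemma}\label{apriori}
The following hold.
\begin{enumerate}
\item[(a)] $\int_0^{t_0}\varphi(s)\,ds=o(\eps)$.
\item[(b)] For $t\in W$ we have $\Phi(t)\lesssim(t-t_c)_++\sqrt{\lambda\eps}$, and the probability that the origin burns during $[t_0,t]$ is $(1-O(\eps))\Phi(t)$.
\item[(c)] For each $\eta>0$ we have $m(t_0,g)\sim M(t_c,g)$, uniformly in $g\geq\eta\eps^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The integral in (a) is at most $\lambda\int_0^{t_0}\chi(s)\,ds\lesssim\lambda\log(1/\lambda)$.

If the origin burns during $[t_0,t]$ then its cluster in $\mc{B}_t$ contains a vertex struck in this period. That has probability at most $M(t,\lambda S\eps)$. After a fire, the origin cannot burn again until its own fire clock or one of its $2d$ growth clocks rings, which happens during $W$ with probability $O(\eps)$. Since $\Phi(t)$ is the expected number of times that it burns, (b) follows from (P2).

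For (c), suppose that a simple path in $\mc{B}_{t_0}$ joins $0$ to a green vertex but is not open in the forest. Then some vertex struck at a time $s\leq t_0$ is joined to this path in $\mc{B}_s$. We sum over the strike and over the first point at which the connection meets the path. By the BK inequality the probability is at most
$$\lambda\int_0^{t_0}\chi(s)\,ds\cdot\chi(t_0)M(t_0,g)\lesssim\sqrt{\lambda/\eps}\,\log(1/\lambda)\,M(t_0,g)=o(\sqrt g).$$
The probability that $0\com\mc{G}$ in $\mc{B}_{t_0}$ differs from $M(t_0,g)$ by at most $(1-g)^{n/4}$. Finally, $M(t_c,g)-M(t_0,g)\lesssim\sqrt{\lambda\eps}=o(\sqrt g)$ by (P3).
\end{proof}

\section{Percolation in an Environment with Sparse Defects}\label{staticsec}

An \emph{environment} is a random family $(p_e)$ of edge probabilities on $\Z^d$ whose law $\bP$ is translation invariant. We write $\bE$ for expectation over the environment. Given the environment, let $P$ and $E$ refer to independent percolation with these probabilities, together with the green vertices. Set
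$$\tau(x,y)=P[x\com y],\hspace{2pc}u(x)=P[x\com\mc{G}],\hspace{2pc}u=u(0).$$
We define $\Pi$ and $\Gamma$ as in Section \ref{gensec}, using the averaged law. We will often use mass transport, that is, the identity $\sum_x\bE[h(0,x)]=\sum_x\bE[h(x,0)]$ for non-negative translation covariant $h$.

\begin{defn}\label{admissible}
A sequence of environments, with associated numbers $t,g,\eps,K$, is \emph{admissible} if $\eps\to0$, $g\to0$, $|t-t_c|\lesssim\eps$, $\eps^{d/2}K^3\to0$, and almost surely
$$p_e\leq p(t)\text{ for all }e,\hspace{2pc}\sum_y\tau(x,y)\leq K\text{ for all }x.$$
\end{defn}

In this section limits are taken along such a sequence. Since $d>6$, we may assume that $K\geq1/\eps$. Homogeneous percolation at time $t=t_c-\eps$ is admissible, by (P2). With $g=\eps$ we call it the \emph{test sequence}; it has $u\asymp\sqrt g$ by (P3).

A \emph{defect} is an edge with $p_e\neq p(t)$, and $\mc{D}_R$ is the event that there is a defect in $\Lambda_R$. For $j\in\{2,3\}$, let $\mu_j$ be any sequence of numbers such that
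\begin{equation}\label{mu}
\bE[u^j]\leq\mu_j,\hspace{2pc}\bE[u^j;\mc{D}_R]=o(\mu_j)\text{ for each fixed }R.
\end{equation}
The aim of this section is the following result.

\begin{prop}\label{static}
There are constants $\kappa,\gamma\in[0,\infty)$, depending only on $d$, such that for every admissible sequence
$$\Pi=\kappa\,\bE[u^2]+o(\mu_2),\hspace{2pc}\Gamma=\gamma\,\bE[u^3]+o(\mu_3+g^{3/2}).$$
\end{prop}

We will repeatedly use one consequence of \eqref{mu}. By the inequality of arithmetic and geometric means, a product of $j$ values of $u(\cdot)$ at fixed vertices has expectation at most $\mu_j$, and its expectation on $\mc{D}_R$ is $o(\mu_j)$.

\subsection{Long triangles}

Let $\tau_-$ be the two-point function of $\P_{t_c-\eps}$. Our percolation is the union of two independent ones, with probabilities at most $p(t_c-\eps)$ and at most $c\eps$, for a constant $c$. Define the symmetric convolution kernel $Q(x,y)=c\eps\sum_{z\sim y}\tau_-(x,z)$. Cutting a path at its first edge that is not open in the first percolation, and using the BK inequality, we obtain
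\begin{equation}\label{simon}
\tau\leq\tau_-+Q\tau,\hspace{2pc}u(x)\leq M(t_c,g)+(Qu)(x).
\end{equation}
By (P1) and (P2),
\begin{equation}\label{Q}
Q(x,y)\lesssim\eps,\hspace{2pc}\sum_yQ(x,y)\lesssim1,\hspace{2pc}|\widehat Q(\xi)|\lesssim\min(1,\eps|\xi|^{-2}).
\end{equation}
For $\sigma>0$, let $\Delta_\sigma(x,z,z',y)$ be the sum of the three terms obtained from $\tau(x,z)\tau(z,z')\tau(z',y)$ by replacing one factor $\tau$ with $\min(\tau,\sigma)$.

\begin{lemma}\label{triangle}
Fix $x,y,y'\in\Z^d$ and $j\in\{2,3\}$. There is a function $\delta(\sigma)$, which tends to $0$ as $\sigma\to0$ and does not depend on the admissible sequence, such that
$$\bE\sum_{z,z'}\Delta_\sigma(x,z,z',y)\,u(z)u(z')u(y')^{j-2}\leq\big(\delta(\sigma)+o(1)\big)\bE[u^j].$$
\end{lemma}
\begin{proof}
Bound the product of the $j$ values of $u$ by the average of their $j$th powers, and apply mass transport to each term. It then suffices to prove the following deterministic bound: with $y-x$ held fixed, the sum of $\Delta_\sigma$ over any two of $x,z,z'$ is at most $\delta(\sigma)+o(1)$.

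Iterating \eqref{simon} gives $\tau\leq\tau_-+G+H$, where $G=\sum_{i=1}^{d-1}Q^i\tau_-$ and $H=Q^d\tau$. Hence also $\min(\tau,\sigma)\leq\min(\tau_-,\sigma)+G+H$. We substitute these bounds and expand.

The terms containing neither $G$ nor $H$ are bounded by critical triangle diagrams with one line truncated at $\sigma$. These tend to $0$ with $\sigma$, by dominated convergence.

A term containing $G$ but not $H$ is a convolution. After dropping the truncation, (P1) and \eqref{Q} bound it by a constant times
$$\int_{[-\pi,\pi]^d}|\xi|^{-6}\min(1,\eps|\xi|^{-2})\,d\xi=o(1).$$

Lastly, the entries of $Q^d$ are $\lesssim\int|\widehat Q|^d\lesssim\eps^{d/2}$, so those of $H$ are $\lesssim\eps^{d/2}K$. The row and column sums of $\tau_-$, $G$ and $H$ are all $\lesssim K$. So a term containing $H$ is $\lesssim\eps^{d/2}K^3=o(1)$.
\end{proof}

\subsection{Arms}

We say that $X=o(Y)$ \emph{away from defects} if for every $\eta>0$ there is an $R$ such that, far enough along the sequence, $|X|\leq\eta Y$ on the complement of $\mc{D}_R$. Let $\nu_y$ be the translate of $\nu$ to $y$.

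\begin{lemma}\label{onearm}
For each cylinder event $F$ and vertex $y$, we have $P[F,\,y\com\mc{G}]=(\nu_y(F)+o(1))\,u$ away from defects.
\end{lemma}
\begin{proof}
Take $y=0$ first. Given $\eta>0$, choose $r$ so that $F$ depends only on edges in $\Lambda_r$, and so that (P4) holds with error at most $\eta$ for sets disjoint from $\Lambda_{r-1}$. Let $D$ be the set of vertices joined to a green vertex off $\Lambda_r$. Let $V$ be the set of vertices of $\Lambda_r$ joined to $D$ by an open edge. Given $D$ and $V$, the edges that do not meet $D$ keep their original law.

The event $\mc{A}=\{0\com V\text{ off }D\}$ agrees with $\{0\com\mc{G}\}$ unless $\Lambda_r$ contains a green vertex, which has probability at most $g|\Lambda_r|$. Outside $\mc{D}_R$, the ratio $u/g$ is asymptotically at least the mean size of the critical cluster of $0$ within $\Lambda_R$. Since $\chi(t_c)=\infty$, we have $g=o(u)$ away from defects. So we may replace $\{0\com\mc{G}\}$ with $\mc{A}$.

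Now let $R>r$, work outside $\mc{D}_R$, and condition on $D$ and on $V\neq\emptyset$. The probability of $\mc{A}$ is at least $p(t)^{dr}$. The probabilities of $\mc{A}$ and of $F\cap\mc{A}$ differ from their values under $\P_{t_c}$ by at most $2\P_{t_c}[\Lambda_r\com\partial\Lambda_R]+o(1)$, which is arbitrarily small for large $R$. So the conditional probability of $F$ given $\mc{A}$ is eventually within $2\eta$ of $\nu(F)$. Averaging over $D$ and $V$ proves the lemma for $y=0$.

By translation the lemma holds at every $y$, with $u(y)$ in place of $u$. For neighbours $x$ and $y$, apply this at both vertices to the event $F$ that $xy$ is open. The two left-hand sides are equal, and $\nu_x(F)=\nu_y(F)>0$ by symmetry and the Harris inequality. Thus $u(y)=(1+o(1))u(x)$ away from defects, which completes the proof.
\end{proof}

Let $a(F;y_1,\ldots,y_l)$ be the $P$-probability that $F$ occurs and that $y_1,\ldots,y_l$ lie in distinct green clusters. By the BK inequality it is at most $\prod_iu(y_i)$.

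\begin{lemma}\label{arms}
Let $j\in\{2,3\}$ and $1\leq l\leq j$. For each cylinder event $F$ and vertices $y_1,\ldots,y_l$ there is a constant $c$ such that, for every admissible sequence,
$$\bE\left[u^{j-l}\,\big|a(F;y_1,\ldots,y_l)-c\,u^l\big|\right]=o(\mu_j).$$
\end{lemma}
\begin{proof}
The case $l=1$ follows from Lemma \ref{onearm} and \eqref{mu}, and we proceed by induction. We may assume that $F$ prescribes the state of every edge in a box $\Lambda_r$. The event $\mc{D}_r$ contributes $o(\mu_j)$, so we work on its complement. There $P[F]$ is bounded below, and $P[\,\cdot\mid F]$ is a product measure.

Let $\mc{A}$ be the event that defines $a(F;y_1,\ldots,y_{l-1})$. Let $\mc{K}$ be the union of the clusters of $y_1,\ldots,y_{l-1}$, and let $\mc{K}_R$ be the part of it reached from these vertices by open paths of at most $R$ edges. Writing $h(X)=P[y_l\com\mc{G}\text{ off }X\mid F]$, we have
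$$a(F;y_1,\ldots,y_l)=E[h(\mc{K});\mc{A}].$$

First we replace $\mc{K}$ with $\mc{K}_R$. This gives the finite sum
$$E[h(\mc{K}_R);\mc{A}]=\sum_Xh(X)\,a\big(F\cap\{\mc{K}_R=X\};y_1,\ldots,y_{l-1}\big).$$
We always have $h(X)\lesssim u(y_l)$, and $h(X)=0$ if $y_l\in X$. Otherwise $h(X)=P[y_l\com\mc{G}\mid F']$, where the cylinder event $F'$ closes the edges meeting $X$ and agrees with $F$ on the other edges of $\Lambda_r$. So Lemma \ref{onearm} gives $h(X)=(c_X+o(1))u$ away from defects, for a constant $c_X$. By the induction hypothesis, $E[h(\mc{K}_R);\mc{A}]$ satisfies the conclusion of the lemma with some constant $c_R$.

Next we bound the error. It arises only if a simple open path from $y_l$ to a green vertex passes through $\mc{K}\setminus\mc{K}_R$, so
$$0\leq h(\mc{K}_R)-h(\mc{K})\lesssim\sum_{z'\in\mc{K}\setminus\mc{K}_R}\tau(z',y_l)u(z').$$
If $\mc{A}$ occurs and $z'\in\mc{K}\setminus\mc{K}_R$, then a simple open path of more than $R$ edges joins some $y_i$, $i<l$, to $z'$. Some vertex $z$ on it has a disjoint connection to a green vertex. One of the two pieces into which $z$ cuts the path has at least $R/2$ edges. By (P2), such a piece exists with probability at most $\min(\tau,\sigma)$ far enough along the sequence, where $\sigma$ is a constant multiple of $R^{-1/2}$. If $l=3$, the other cluster in $\mc{K}$ supplies one more disjoint connection to a green vertex. The BK inequality and Lemma \ref{triangle} now give
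$$\bE\Big[u^{j-l}\,E[h(\mc{K}_R)-h(\mc{K});\mc{A}]\,;\mc{D}_r^c\Big]\leq(\delta_R+o(1))\mu_j,$$
where $\delta_R\to0$ as $R\to\infty$. Applying what we have proved to the test sequence shows that $|c_R-c_{R'}|\leq\delta_R+\delta_{R'}$. We take $c=\lim c_R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{static}]
The statement about $\Pi$ follows from the case $l=j=2$ of Lemma \ref{arms}.

For $\Gamma$, call an open edge a \emph{bridge} if it lies on no open cycle. Removing the bridges splits each cluster into \emph{blobs}, which are single vertices or $2$-edge-connected graphs. An \emph{arm} of a blob is either a green vertex in it, or a bridge out of it beyond which there is a green vertex. Let $\deg\mc{S}$ be the number of arms of the blob $\mc{S}$.

The blobs of a cluster form a finite tree. Attach a leaf for each of the $J$ green vertices, and count degrees in the subtree spanned by these leaves. This gives $(J-2)_+=\sum_{\mc{S}}(\deg\mc{S}-2)_+$. By \eqref{GammaJ} and mass transport,
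\begin{equation}\label{blob}
\Gamma=\bE E\left[(\deg\mc{S}-2)_+/|\mc{S}|\right],
\end{equation}
where $\mc{S}$ is now the blob of the origin. We split \eqref{blob} into three parts.

\emph{Large blobs.} At most $2d+1$ arms start at any one vertex. By mass transport, the contribution from $|\mc{S}|>|\Lambda_R|$ is therefore at most $2d+1$ times the probability that $|\mc{S}|>|\Lambda_R|$, $\deg\mc{S}\geq3$ and an arm starts at $0$. On this event $\mc{S}$ contains a closed trail through $0$ that leaves $\Lambda_R$. Choose two further arms. By Menger's theorem and $2$-edge-connectivity, their starting points can be joined to the trail by two edge-disjoint paths in $\mc{S}$, possibly of length zero. Stop these paths when they first meet the trail, at $z$ and $z'$.

The points $0,z,z'$ cut the trail into three edge-disjoint pieces, one of which visits at least $R/3$ vertices. Each of the three points also has its own disjoint connection to a green vertex. By the BK inequality, the $P$-probability of the event is at most $\sum_{z,z'}\Delta_\sigma(0,z,z',0)u(z)u(z')u(0)$ with $\sigma\lesssim R^{-1/2}$. By Lemma \ref{triangle} the contribution is at most $(\delta_R+o(1))\mu_3$, where $\delta_R\to0$.

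\emph{Atypical small blobs.} Suppose that $|\mc{S}|\leq|\Lambda_R|$ and $\deg\mc{S}\geq3$. We use the BK inequality again, and allow constants to depend on $R$. Blobs containing a green vertex contribute $\lesssim g\,\bE[u^2]=o(\mu_3+g^{3/2})$. Blobs with at least four bridges among their arms contribute $\lesssim\bE[u^4]\leq M(t,g)\mu_3=o(\mu_3)$. Among the rest, those having a bridge that is not an arm and leads to more than $R'$ vertices contribute $\lesssim(R'^{-1/2}+o(1))\mu_3$. We choose $R'=R'(R)$ so that this last contribution is at most $(1/R+o(1))\mu_3$.

\emph{The main term.} In the remaining case $\mc{S}$ has exactly three arms, all of them bridges, leading to vertices $y_1,y_2,y_3$. Closing these bridges leaves the origin in a cluster $X$ that has no green vertex. There are finitely many possibilities for $X$ and the three bridges, and each determines $\mc{S}$. Let $F_X$ be the cylinder event that the subgraph $X$ is a cluster. The $P$-probability of a given possibility is
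$$(1-g)^{|X|}\,a(F_X;y_1,y_2,y_3)\prod_e\frac{p_e}{1-p_e},$$
where the product is over the three bridges. By Lemma \ref{arms} and \eqref{mu}, the total contribution is $\gamma_R\,\bE[u^3]+o(\mu_3)$ for a constant $\gamma_R$.

The test sequence shows that $(\gamma_R)$ is Cauchy, and we take $\gamma=\lim\gamma_R$.
\end{proof}

\subsection{Identifying the constants}

\begin{corollary}\label{constants}
The constants $\kappa$ and $\gamma$ are positive. With $A=(3\gamma)^{-1/2}$ and $B=1/(2\kappa)$, the asymptotics \eqref{AB} hold and $M(t_c,g)\sim A\sqrt g$ as $g\to0$. In particular,
$$\varphi_*=\kappa A^2=\frac{\kappa}{3\gamma}.$$
\end{corollary}
\begin{proof}
We apply Proposition \ref{static} to homogeneous percolation with $t\uparrow t_c$. By Russo's formula, $\chi'(t)=2\lim_{g\to0}\Pi/g^2$, while $u/g\to\chi(t)$. Letting $g\to0$ fast enough, we find $\chi'(t)/\chi(t)^2\to2\kappa$. Together with (P2), this gives $\kappa>0$ and $B=1/(2\kappa)$.

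Letting $t\uparrow t_c$ fast enough instead, and using \eqref{Nm}, we find
$$2\int_0^gM(t_c,g')\,dg'-gM(t_c,g)=\gamma M(t_c,g)^3+o(g^{3/2}).$$
So any subsequential limit $w(x)$ of the concave functions $g^{-1/2}M(t_c,xg)$ satisfies $2\int_0^xw-xw=\gamma w^3$, and $w\asymp\sqrt x$. Differentiation shows that $x/w-3\gamma w$ is constant, and letting $x\to0$ shows that the constant is zero. Hence $\gamma>0$ and $w=A\sqrt x$. The tail in \eqref{AB} follows from Karamata's Tauberian theorem.
\end{proof}

\section{The Forest as an Environment}\label{envsec}

The environment provided by Lemma \ref{ages} need not be admissible, since parts of it might be supercritical. We repair it by discarding very large clusters. Little mass is lost, because such clusters are struck by lightning quickly. Set
$$L=\eps^{-1-d/6+\zeta},\hspace{2pc}\beta=\frac1{\lambda L},\hspace{2pc}\rho(t)=\frac{\E[C_t]}{L}=\beta\varphi(t).$$
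Since $\alpha>6/d$, we can fix $\zeta\in(0,\frac12)$ so small that $\beta=o(\eps)$. For the proof of Theorem \ref{tailthm} we also take $\zeta<\delta$. Note that $\eps^{-2}\leq L\leq n/4$ for small $\lambda$. By Lemma \ref{apriori},
\begin{equation}\label{rho}
\int_W\rho(t)\,dt\lesssim\eps\beta=o(\eps^2).
\end{equation}

\begin{prop}\label{closure}
For each $t\in W$ there is an environment with the following property. Write $m_j(t,g)=\bE[u^j]$. Then, uniformly in $t\in W$ and $g\lesssim\eps^2$, we have $u\lesssim\eps$ and the quantities $m,\Pi,\Gamma$ of the forest satisfy
\begin{align}
m&=m_1+O(\rho),\label{m1}\\
\Pi&=\kappa m_2+o(m_2+g+\lambda^2)+O(\eps\rho),\label{m2}\\
\Gamma&=\gamma m_3+o\big(m_3+(g+\lambda^2)^{3/2}\big)+O(g\rho).\label{m3}
\end{align}
\end{prop}
\begin{proof}
It suffices to work along an arbitrary sequence of values of $(\lambda,n,t,g)$. We call a quantity \emph{negligible} if it is smaller than every power of $\lambda$. Since $\rho\geq1/L$, negligible quantities are $O(\eps\rho)$.

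\emph{Construction.} Extend the edge probabilities of Lemma \ref{ages} periodically to $\Z^d$, and sample an independent percolation $\omega$ on $\Z^d$ with these probabilities. Mark each vertex independently with probability $1/L$. Let $\mc{M}$ be the union of the clusters that contain a mark, and close all edges meeting $\mc{M}$. Given the ages and $\mc{M}$, the resulting configuration $\omega'$ is again an independent percolation, in which the edges meeting $\mc{M}$ have probability zero and the other probabilities are unchanged.

Let $L_1=L\log^2(1/\lambda)$. In this environment let $Y(x)=E[|\mc{C}(x)|;|\mc{C}(x)|>L_1]$, where $\mc{C}(x)$ is the cluster of $x$. Then $\bE[Y(0)]\leq\sum_{k>L_1}ke^{-k/L}$ is negligible. We obtain our final environment by also setting $p_e=0$ on all edges at vertices with $Y>1$. The probability that this last step changes the cluster of a given vertex is negligible, by a union bound over the vertices within distance $L_1$.

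The final environment has $p_e\leq p(t)$, so $u\lesssim\eps$. By (P2) it also has
$$\sum_y\tau(x,y)\leq1+\sum_{k\leq L_1}\P_t[|\mc{C}|\geq k]\lesssim\eps L_1\quad\text{for every }x.$$
Since $\eps^{d/2}(\eps L_1)^3=\eps^{3\zeta}\log^6(1/\lambda)\to0$, it is admissible.

\emph{Comparison with the forest.} Place marks on the torus as well, and call a cluster \emph{exceptional} if it is marked or has at least $n/4$ vertices. We may explore the clusters of $0$ and $e_i$ in the forest and in $\omega$ with the same outcomes, stopping each exploration when it has found $n/4$ vertices. In both settings the cluster of a given vertex is exceptional with probability at most $\E[\min(1,C_t/L)]\leq\rho$.

It follows that $m$ changes by $O(\rho)$ when we pass to $\omega'$. Similarly $\Gamma$ changes by $O(g\rho)$, because it is the mean of a function of the cluster size with values in $[0,g]$. Pairs of clusters that are not exceptional contribute equally to $\Pi$ in the two settings. In the forest, given an exceptional cluster, a distinct neighbouring cluster is green with probability at most $M(t,g)\lesssim\eps$. In $\omega'$ a vertex of $\mc{M}$ is isolated, so its cluster is green with probability $g$, and unmarked exceptional clusters have negligible probability. So $\Pi$ changes by $O(\eps\rho)$.

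\emph{Defects.} By Proposition \ref{static}, it remains to check \eqref{mu} with $\mu_j=m_j+(g+\lambda^2)^{j/2}$. Fix $R$ and let $I(x)$ indicate a defect in $x+\Lambda_R$. We claim that $\bP[\mc{D}_R]\to0$ and that $\bP[(QI)(0)>\eta]$ is negligible for each $\eta>0$.

Let $r\geq2R$. If $I(x)=1$ then at least one of the following occurs.
\begin{enumerate}
\item[(i)] In the periodic extension of $\mc{B}_t$, the box $x+\Lambda_R$ is joined to $x+\partial\Lambda_r$, or else a vertex of $x+\Lambda_r$ has been struck by time $t$.
\item[(ii)] The same holds with marks in place of strikes, and with a homogeneous percolation of parameter $p(t)$ that contains $\omega$ in place of $\mc{B}_t$.
\item[(iii)] Some vertex of $x+\Lambda_R$ has $Y>1$.
\end{enumerate}
Event (iii) has negligible probability, and Markov's inequality deals with it. By (P2), events (i) and (ii) have probability $O(|\Lambda_R|r^{-1/2})+o(1)$, which is as small as we wish for a large fixed $r$. As $x$ ranges over $\Lambda_{n/4}$, the events of each type split into $(2r+1)^d$ families of independent events. The mass of $Q(0,\cdot)$ outside $\Lambda_{n/4}$ is $\lesssim\eps^{-2}/n=o(1)$, by Markov's inequality and the bound $\E_t|\mc{C}|^2\leq\chi(t)^3$ of \cite{AN}. By \eqref{Q} we have $\sum_xQ(0,x)^2\lesssim\eps$, so Hoeffding's inequality proves the claim.

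By \eqref{simon} and Jensen's inequality, $u^j\lesssim g^{j/2}+\sum_xQ(0,x)u(x)^j$. Mass transport now gives
$$\bE[u^j;\mc{D}_R]\lesssim g^{j/2}\bP[\mc{D}_R]+\bE\left[u^j\,(QI)(0)\right]\leq o(g^{j/2})+\eta\,m_j+o(\lambda^j).$$
Since $\eta$ is arbitrary, \eqref{mu} holds.
\end{proof}

\section{Self-Organization}\label{socsec}

Lemma \ref{burgers} and Proposition \ref{closure} give two equations for three moments. We now show that, together with the initial condition at $t_0$, they determine everything.

\subsection{An upper bound on the burning rate}

Call $g_*=g_*(\lambda)$ an \emph{intermediate scale} if
$$\eps\beta\ll g_*\ll\eps^2\quad\text{and}\quad\lambda/\sqrt{g_*}\to\ell\in[0,\infty).$$
Such scales exist with $\ell=0$, and they all satisfy $\beta\ll\sqrt{g_*}$. Given a continuously differentiable probability density $\phi$ with compact support in $(0,S)$, write $\langle X\rangle=\int\phi(s)X(t_0+\eps s)\,ds$.

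\begin{lemma}\label{moments}
Let $g_*$ be an intermediate scale. Every sequence $\lambda\to0$ has a subsequence along which $\langle\varphi\rangle\to\bar\varphi$ and $g_*^{-j/2}\langle m_j(\cdot,xg_*)\rangle\to w_j(x)$ for $j=1,2,3$ and all $x>0$. The function $w_1$ is concave, and
\begin{equation}\label{weqs}
\kappa w_2+\ell w_1=\bar\varphi\,x,\hspace{2pc}\gamma w_3=2\int_0^xw_1(y)\,dy-xw_1.
\end{equation}
\end{lemma}
\begin{proof}
Fix $x$ and let $g=xg_*$. Integrating Lemma \ref{burgers} over $W$ gives $\int_W\Pi\,dt\leq N(t_1,g)+g\Phi(t_1)\lesssim g\eps$. By \eqref{rho}, \eqref{m2} and then \eqref{m1},
\begin{equation}\label{L2}
\int_Wm_2\,dt\lesssim\eps g_*,\hspace{2pc}\int_Wm\,dt\lesssim\eps\sqrt{g_*}.
\end{equation}
Since $N\leq gm$, integration by parts gives $\langle\partial_tN\rangle=O(g_*^{3/2}/\eps)=o(g_*)$. Hence
$$\langle\Pi\rangle+\lambda\langle m\rangle=g\langle\varphi\rangle+o(g_*).$$
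The numbers $\langle\varphi\rangle$ are bounded. The functions $x\mapsto g_*^{-1/2}\langle m(\cdot,xg_*)\rangle$ are increasing, concave and locally bounded. So both converge along a subsequence. Equations \eqref{Nm} and \eqref{m1}--\eqref{m3} then give the remaining limits and \eqref{weqs}.
\end{proof}

For each $x$, the numbers $w_j(x)$ are limits of the first three moments of a non-negative random variable, namely $u/\sqrt{g_*}$ at a random time.

\begin{lemma}\label{upper}
For each $s\in(0,S)$ we have $\limsup\eps^{-1}\Phi(t_0+\eps s)\leq\varphi_*s$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{moments} with $\ell=0$, and let $c=\sqrt{\bar\varphi/\kappa}$. Then $w_2=c^2x$, so Jensen's inequality gives $w_1\leq c\sqrt x$ and $w_3\geq c^3x^{3/2}$. By \eqref{weqs},
$$-\frac{d}{dx}\left(\frac1{x^2}\int_0^xw_1\right)=\frac{\gamma w_3}{x^3}\geq\gamma c^3x^{-3/2}.$$
Integrating over $[1,\infty)$ gives $2\gamma c^3\leq\int_0^1w_1\leq\frac23c$. Hence $\bar\varphi=\kappa c^2\leq\kappa/(3\gamma)=\varphi_*$.

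Thus $\limsup\langle\varphi\rangle\leq\varphi_*$ for every $\phi$. This bounds the growth of $\Phi$ over $[t_0+\eta\eps,t_0+s\eps]$ for each $\eta>0$. By Lemma \ref{apriori}(b) we have $\Phi(t_0+\eta\eps)\lesssim\eta\eps+o(\eps)$, and we let $\eta\to0$.
\end{proof}

\subsection{Characteristic curves}

Fluctuations of the environment can only increase the rate of merging. More precisely, $m_2\geq m_1^2$ and Proposition \ref{closure} give
\begin{equation}\label{jensen}
\Pi\geq\kappa(\partial_gN)^2-o(\eps^2)-O(\eps\rho),
\end{equation}
uniformly in $t\in W$ and $0\leq g\lesssim\eps^2$. This turns Lemma \ref{burgers} into one half of a Burgers equation, which we integrate along curves modelled on the characteristics of \cite{RT,CFT}. For $a\in(0,S)$ define
$$v_a(t)=\big(\varphi_*a\eps-\Phi(t)\big)_+,\hspace{2pc}g_a(t)=2\kappa\int_t^{t_1}v_a(s)\,ds.$$
Note that $g_a\lesssim\eps^2$.

\begin{lemma}\label{chars}
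For each $s\in(0,S)$ we have $\eps^{-1}\Phi(t_0+\eps s)\to\varphi_*s$. Moreover, for each $a\in(0,S)$,
\begin{equation}\label{along}
\int_W\big(m(t,g_a(t))-v_a(t)\big)^2dt=o(\eps^3).
\end{equation}
\end{lemma}
\begin{proof}
Fix $a$, drop it from the notation, and let $F(t)=N(t,g(t))+g(t)\Phi(t)$. We use Lemma \ref{burgers}, then \eqref{jensen} and the identity $v\Phi=v(\varphi_*a\eps-v)$, to obtain
\begin{align*}
F'(t)&=\Pi+\lambda m-2\kappa v\,(\partial_gN+\Phi)\\
&\geq\kappa(\partial_gN-v)^2+\kappa v^2-2\kappa\varphi_*a\eps\,v-o(\eps^2)-O(\eps\rho).
\end{align*}
We have $F(t_1)=0$. Writing $g_0=g(t_0)$, Lemma \ref{apriori}(c), Corollary \ref{constants} and \eqref{Nm} give $F(t_0)=\frac23Ag_0^{3/2}+o(\eps^3)$. Integrating over $W$ and using \eqref{rho},
$$\kappa\int_W(\partial_gN-v)^2dt+\kappa\int_Wv^2dt\leq\varphi_*a\eps\,g_0-\tfrac23Ag_0^{3/2}+o(\eps^3).$$
The maximum of the first two terms on the right, over all $g_0\geq0$, is $(\varphi_*a\eps)^3/(3A^2)$. Since $\varphi_*=\kappa A^2$, we arrive at
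\begin{equation}\label{energy}
\int_W(\partial_gN-v)^2dt+\int_Wv^2dt\leq\eps^3\int_0^S\varphi_*^2(a-s)_+^2\,ds+o(\eps^3).
\end{equation}

On the other hand, Lemma \ref{upper} gives $\liminf\eps^{-1}v(t_0+\eps s)\geq\varphi_*(a-s)_+$ for each $s$. So the second integral in \eqref{energy} already exhausts the right-hand side. It follows that the first integral is $o(\eps^3)$, which gives \eqref{along}, and that $\eps^{-1}v(t_0+\eps s)\to\varphi_*(a-s)_+$ in $L^2(0,S)$. As $\Phi$ is increasing, the first claim follows for all $s<a$, and $a$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ratethm}]
Since $t_c-t_0=o(\eps)$, Lemma \ref{chars} gives $\Phi(t_c+\eps)\sim\varphi_*\eps$ and $\Phi(t_c)=o(\eps)$. The statement about the probability of burning follows from Lemma \ref{apriori}(a) and (b).
\end{proof}

\subsection{Rigidity of the moment equations}

Let $U=U_\ell(x)$ be the positive solution of $\kappa U^2+\ell U=\varphi_*x$. Explicitly,
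\begin{equation}\label{U}
U_\ell(x)=\sqrt{A^2x+B^2\ell^2}-B\ell=\frac{A}{2\sqrt\pi}\int_0^\infty(1-e^{-xy})\,y^{-3/2}e^{-(B\ell/A)^2y}\,dy.
\end{equation}

\begin{lemma}\label{rigid}
For every intermediate scale $g_*$ and every $x>0$,
\begin{equation}\label{laplace}
\frac1\eps\int_{t_c}^{t_c+\eps}\left|\frac{m(t,xg_*)}{\sqrt{g_*}}-U_\ell(x)\right|dt\to0.
\end{equation}
\end{lemma}
\begin{proof}
Take any limit as in Lemma \ref{moments}. By Lemma \ref{chars} we now know that $\bar\varphi=\varphi_*$. Since $w_1^2\leq w_2$, the first equation in \eqref{weqs} gives $w_1\leq U$. Hence
$$Z(x)=\int_0^x(U-w_1)\,dy\geq0.$$
With $b=\ell/\varphi_*$ we have $x=3\gamma U^2+bU$. Consequently $1/U'=6\gamma U+b$ and $2\int_0^xU-xU=\gamma U^3$. So \eqref{weqs} can be written as
$$w_1=U-Z',\hspace{1.5pc}w_2=U^2+\frac{b}{3\gamma}Z',\hspace{1.5pc}w_3=U^3+\frac{xZ'-2Z}{\gamma}.$$
The polynomial $y(y-U)^2$ is non-negative for $y\geq0$. Therefore
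$$0\leq3\gamma\left(w_3-2Uw_2+U^2w_1\right)=U(6\gamma U+b)Z'-6Z=\frac{UZ'}{U'}-6Z.$$
This says that $Z/U^6$ is non-decreasing. But $Z\leq xU=O(U^3)$ as $x\to\infty$, so $Z$ vanishes identically.

Thus $w_1=U$ and $w_2=U^2$, which means that $\langle\bE[(u/\sqrt{g_*}-U)^2]\rangle\to0$. This holds for every $\phi$. The first bound in \eqref{L2} and the Cauchy-Schwarz inequality control the times near the ends of $W$. Now \eqref{m1} and \eqref{rho} give \eqref{laplace}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tailthm}]
Let $g_*=1/k$. Passing to a subsequence, we may assume that $\lambda\sqrt k\to\ell$ and that $g_*/\eps^2$ converges in $[0,\infty]$. We claim that \eqref{laplace} holds in every case.

If $g_*/\eps^2\to0$ then $g_*$ is an intermediate scale, because $\zeta<\delta$, and Lemma \ref{rigid} applies. In the other two cases $\ell=0$.

Suppose that $g_*/\eps^2\to\infty$, and let $g=xg_*$. The cluster of the origin can only grow until it burns, so $m(t_0,g)-\Phi(t)\leq m(t,g)\leq M(t,g)$. Both bounds are asymptotic to $A\sqrt g$, by Lemma \ref{apriori}, (P3) and Corollary \ref{constants}.

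Suppose that $g_*\asymp\eps^2$, and write $t=t_0+\eps s$. By Lemma \ref{chars}, both $v_a(t)$ and $A\sqrt{g_a(t)}$ equal $\eps\varphi_*(a-s)_++o(\eps)$, uniformly in $s\in[0,2]$. Fix $x$, take $S$ large, and let $a$ range over a fine finite grid in $(0,S)$. For each $s\in[0,2]$, the point $xg_*$ lies between two of the values $g_a(t)$ for which $v_a(t)/\eps$ is as close as we wish to $A\sqrt{xg_*}/\eps$. Since $m$ is increasing in $g$, \eqref{along} gives \eqref{laplace}.

It remains to invert the transform. Along a further subsequence, for almost every $s\in[0,1]$ we have
$$\sqrt k\,\E\left[1-(1-x/k)^{C_{t_c+\eps s}}\right]\to U_\ell(x)$$
for all rational $x>0$, and hence for all $x>0$. By \eqref{U} and the continuity theorem for Laplace transforms, applied to the monotone functions $y\mapsto\sqrt k\,\P[C_{t_c+\eps s}\geq yk]$,
$$\sqrt k\,\P[C_{t_c+\eps s}\geq k]\to\frac{A}{2\sqrt\pi}\int_1^\infty y^{-3/2}e^{-(B\ell/A)^2y}\,dy=\lim\sqrt k\,\pi_\lambda(k).$$
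The left-hand side is at most $2\sqrt k\,m(t_c+\eps s,1/k)$, which is uniformly integrable in $s$ by \eqref{laplace}. So the convergence holds in $L^1(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{firethm}]
As $\alpha>18/(d+12)$, we can choose $\zeta$ so small that $\eps\beta\ll\lambda^2$. Then $g_*=\lambda^2$ is an intermediate scale with $\ell=1$. By Lemma \ref{rigid}, the concave functions $x\mapsto(\eps\lambda)^{-1}\int_{t_c}^{t_c+\eps}m(t,x\lambda^2)\,dt$ converge to $U_1$. Their derivatives therefore converge too, so for each $x>0$,
$$\frac1\eps\int_{t_c}^{t_c+\eps}\lambda\,\E\left[C_t(1-x\lambda^2)^{C_t-1}\right]dt\to U_1'(x)=\varphi_*\left(1+\frac{A^2x}{B^2}\right)^{-1/2}.$$
The integral is the expected sum of $(1-x\lambda^2)^{k-1}$ over the fires that burn the origin during $[t_c,t_c+\eps]$, where $k$ is the size of the fire. By Lemma \ref{apriori}, the expected numbers of fires at the origin before $t_c$, and of repeated fires there by time $t_c+\eps$, are both $o(\eps)$. Dividing by the probability in Theorem \ref{ratethm}, we find that the conditional Laplace transform of $\lambda^2\Xi$ tends to $(1+A^2x/B^2)^{-1/2}$. This is the Laplace transform of $\frac{A^2}{2B^2}\mc{N}^2$.
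\end{proof}

\end{document}
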